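\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\def\cF{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}

\begin{document}
\title[Smooth equilibria on an open set of toroidal domains]{Existence of smooth magnetohydrostatic equilibria with nested pressure surfaces on an open set of toroidal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the magnetohydrostatic equations, or equivalently steady Euler flows, in a solid torus. We exhibit a non-empty open set of smooth domains, each of which carries a smooth equilibrium whose pressure has nested toroidal level sets and vanishes near the boundary. The existence of such equilibria therefore needs no symmetry, continuous or discrete, and it is stable under arbitrary small deformations of the wall. This is contrary to the expectation behind Grad's conjecture. The field lines of our solutions are all closed, and smoothness then forces the lines on a pressure surface to have the same period. The main idea is to solve for the period together with the toroidal current, which is what keeps the lines closed.
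\end{abstract}

\section{Introduction}

This paper is about the magnetohydrostatic system
\begin{equation}\label{eq}
\left\{\begin{aligned}
&\curl B\times B=\nabla p,\qquad \dv B=0 &&\text{in }\Omega\\
&B\cdot\nu=0 &&\text{on }\partial\Omega
\end{aligned}\right.\,.
\end{equation}
Here $\Omega\subset\R^3$ is a smooth solid torus with outer normal $\nu$, $B$ is the magnetic field and $p$ is the plasma pressure. The same system describes a steady incompressible Euler flow with velocity $B$ and Bernoulli function $-p$. A plasma is confined when $p$ is non-constant, is constant on $\partial\Omega$, and has nested tori as level sets. Our goal is to construct smooth solutions of this kind in a \emph{prescribed} domain with no symmetry.

In an axisymmetric domain the problem reduces to the Grad--Shafranov equation. Without symmetry, Grad \cite{G67,G85} argued that resonances at closed field lines prevent the existence of smooth families of such solutions; see \cite{CDG} for a recent formulation of his conjecture. The existence results known to us are of three types. Lortz \cite{Lo} built smooth equilibria with closed field lines in domains that are symmetric under a plane reflection, and Drivas, Elgindi and Ginsberg \cite{DEG} developed his method in the same symmetry class. Bruno and Laurence \cite{BL} treated perturbations of axisymmetric domains, and Enciso, Luque and Peralta-Salas \cite{ELP} treated domains far from axisymmetry, but in both works the pressure is a step function and the field is discontinuous. Finally, smooth counterexamples to Grad's conjecture have recently been announced by G\'omez-Serrano, Liehr and Taylor \cite{GLT} and by Landreman \cite{La}. As we understand these two preprints, the domain there is produced along with the solution and retains a discrete symmetry. Formal expansions in non-symmetric tori go back to Weitzner \cite{W}.

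All of this is compatible with the weakest form of the conjecture, which is the one relevant to the boundary value problem: that the domains carrying a smooth equilibrium with non-constant pressure are exceptional. We show that they contain an open set.

Our starting point is the work of Carrillo and Shu \cite{CS} on the pressureless Euler--Poisson equations. There all characteristics are periodic, and a global smooth solution can exist only if their periods coincide. This produces an equality constraint on the data, which they analyze by expanding the period near the equilibrium point. The characteristics of \eqref{eq} are the field lines, and when these are closed the same kind of constraint appears. We make it part of the system to be solved.

\subsection{Lagrangian formulation \& Closed-line fields}

Let $D$ be the closed unit disc, $\T=\R/\mathbb{Z}$ and $M=D\times\T$. Points of $M$ are written $x=(a,s)$, vectors are written $v=(v',v_3)$, and $n=(a,0)$ is the normal to $\partial M$. The operators $\nabla$, $\dv$, $\curl$ on $M$ are the flat ones, and $\av{f}=\int_0^1 f\rd s$. Polar coordinates on $D$ are $(r,\theta)$, with orthonormal frame $e_r,e_\theta,e_3$. The word smooth always means $C^\infty$ up to the boundary.

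\begin{definition}
A vector field $B$ on $\overline\Omega$ is a \emph{closed-line field} if there are a smooth diffeomorphism $X:M\to\overline\Omega$ with $\det\nabla X>0$ and a smooth function $q:D\to(0,\infty)$ such that
\[
B\circ X=q^{-1}\partial_sX .
\]
It is a \emph{closed-line vacuum field} if moreover $\dv B=0$ and $\curl B=0$.
\end{definition}

Such a field vanishes nowhere and is tangent to $\partial\Omega$. Its line with label $a$ is closed and has period $q(a)=\oint\rd\ell/|B|$. We use $X$ to identify functions on $M$ and on $\overline\Omega$. Part (i) of the next lemma is the counterpart of the equal-period condition of \cite{CS}. It is classical in plasma physics \cite{N,G67}.

\begin{lemma}\label{lem_lag}
Let $B$ be a closed-line field.
\begin{itemize}
\item[(i)] If $(B,p)$ solves \eqref{eq}, then $\rd q\wedge\rd p=0$. Hence all the lines on a connected regular level set of $p$ have the same period.
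\item[(ii)] Let $P,W$ be smooth functions with $W'(q)=qP'(q)$, and set
\begin{equation}\label{eta}
\eta=q^{-1}\sum_{i=1}^3\partial_sX^i\,\nabla X^i+W(q)e_3 .
\end{equation}
Then $(B,P(q))$ solves \eqref{eq} if and only if there is a function $\sigma=\sigma(a)$ such that
\begin{equation}\label{eqlag}
\partial_s\det\nabla X=0,\qquad \curl\eta=\sigma e_3 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
The flux form of $B$ pulls back to $q^{-1}\det\nabla X\rd a_1\wedge\rd a_2$. It is closed exactly when $\partial_s\det\nabla X=0$. The one-form dual to $B$ pulls back to $\beta=q^{-1}\partial_sX\cdot\rd X$, and the force balance becomes
\begin{equation}\label{force}
\iota_{\partial_s}\rd\beta=q\rd p .
\end{equation}
This gives $\partial_sp=0$ and, by Cartan's formula, $\partial_s\beta=q\rd p+\rd\beta_3$. Averaging in $s$ we get $q\rd p=-\rd\av{\beta_3}$, and (i) follows by differentiation. For $p=P(q)$, equation \eqref{force} says that $\iota_{\partial_s}\rd(\beta+W(q)\rd s)=0$, that is, $\curl\eta=\sigma e_3$ for some function $\sigma$. Taking the divergence gives $\partial_s\sigma=0$.
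\end{proof}

The function $\sigma$ is the density of the current through a cross-section $\{s=\text{const}\}$.

\subsection{Main results}

Our first theorem says that every closed-line vacuum field survives any small change of the domain and the addition of any small pressure profile.

\begin{theorem}\label{thm1}
Let $\Omega_0$ carry a closed-line vacuum field $B_0$, given by $(X_0,q_0)$. Let $I\subset(0,\infty)$ be a compact interval whose interior contains $q_0(D)$. There are $\epsilon_0,C>0$ with the following property. If $\Phi:\overline\Omega_0\to\R^3$ and $P:I\to\R$ are smooth and
\[
\epsilon:=\|\Phi-\mathrm{id}\|_{C^7}+\|P\|_{C^7}<\epsilon_0 ,
\]
then $\Omega=\Phi(\Omega_0)$ carries a closed-line field $B$, given by some $(X,q)$, such that $(B,P(q))$ is a smooth solution of \eqref{eq}. Moreover
\begin{equation}\label{close}
\|X-X_0\|_{C^2}+\|\partial_sX-\partial_sX_0\|_{C^2}+\|q-q_0\|_{C^2}\le C\epsilon .
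\end{equation}
\end{theorem}

For example, let $\Omega_0$ be a solid torus of revolution and let $(R,\varphi,Z)$ be cylindrical coordinates. Then $B_0=\nabla\varphi$ is a closed-line vacuum field with $q_0=2\pi R^2$. Therefore \emph{every} smooth domain close to $\Omega_0$ carries a smooth steady Euler flow with non-constant Bernoulli function. In this example the pressure surfaces run into the wall. A different choice of $\Omega_0$ gives confinement.

\begin{theorem}\label{thm2}
There is a solid torus $\Omega_0$ with the following property. For each $\lambda\in(0,1)$ there is $\epsilon_1>0$ such that every domain $\Omega=\Phi(\Omega_0)$, with $\Phi$ smooth and $\|\Phi-\mathrm{id}\|_{C^7}<\epsilon_1$, carries a smooth solution $(B,p)$ of \eqref{eq} satisfying:
\begin{itemize}
\item $B$ is a closed-line field. It has a smooth first integral $\psi$, constant on $\partial\Omega$, whose level sets are one closed line (the axis) and nested tori filling $\overline\Omega$.
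\item $p$ is a non-increasing function of $\psi$, and $p=0$ near $\partial\Omega$.
\item $\{p>0\}$ is an open solid torus of volume at least $\lambda|\Omega|$, in which $\nabla p\ne0$ away from the axis.
\end{itemize}
\end{theorem}

If the domain is not prescribed, the layer where $p=0$ can be removed, and the solution can still be made completely asymmetric.

\begin{theorem}\label{thm3}
There is a continuous one-parameter family of smooth solutions $(\Omega'_\epsilon,B_\epsilon,p_\epsilon)$ of \eqref{eq}, no two of which are related by isometries and rescalings, such that:
\begin{itemize}
\item $B_\epsilon$ vanishes nowhere, $p_\epsilon$ is constant on $\partial\Omega'_\epsilon$, and $\nabla p_\epsilon$ vanishes only on one closed line. The other level sets of $p_\epsilon$ are nested tori.
\item The identity is the only Euclidean isometry that preserves $\Omega'_\epsilon$.
\end{itemize}
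\end{theorem}

\subsection{Sketch of the proof \& Plan of the paper}

In Section \ref{sec_main} we solve \eqref{eqlag} for $(X,q,\sigma)$ by the implicit function theorem. The unknown $X$ is periodic in $s$ from the outset, so the lines are closed by construction. The relation $p=P(q)$ builds in the equal-period condition. No derivatives are lost in a space where $X$ and $\partial_sX$ have the same regularity. This is the cancellation in Cauchy's invariants that is familiar from the Lagrangian theory of the Euler equations \cite{EM,ZF}.

The linearization is a div--curl system with the extra constraint that the transverse field has zero average on every line, and $\sigma$ is the Lagrange multiplier of this constraint. At a vacuum field the system is coercive. We solve it in Section \ref{sec_lin}. Theorems \ref{thm2} and \ref{thm3} also need a vacuum field whose period has a non-degenerate minimum. We obtain one in Section \ref{sec_ripple} from a local expansion of the period in a rippled torus.

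\begin{remark}
We comment on the relation to earlier work and on the limits of the results.
\begin{itemize}
\item The choice $p=P(\oint\rd\ell/|B|)$ is due to Lortz \cite{Lo}. In his iteration it is the reflection symmetry that keeps the lines closed. What is new here is that the current $\sigma$ can do this in any nearby domain.
\item Our fields have no magnetic shear and our pressures are small. We prove nothing about sheared equilibria, for which Grad's resonances may well prevent existence in generic domains.
\item We do not claim that the layer $\{p=0\}$ in Theorem \ref{thm2} can be removed for every $\Omega$. If $\partial\Omega$ is a regular pressure surface, Lemma \ref{lem_lag} forces $q$ to be constant on it, which is an additional condition.
\end{itemize}
\end{remark}

\section{Proof of the main results by field line tracing}\label{sec_main}

Throughout this section $j=\det\nabla X_0$ and $G=j^{-1}(\nabla X_0)^T\nabla X_0$. The matrix $G$ is smooth, symmetric and positive definite. By Lemma \ref{lem_lag}, $j$ is independent of $s$. We will use the spaces
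\begin{align*}
\mathcal{X}&=\{\xi\in H^4(M;\R^3):\ \partial_s\xi\in H^4,\ \av{\xi}=0,\ \xi\cdot n=0\text{ on }\partial M\},\\
\mathcal{V}&=\{v\in H^4(M;\R^3):\ \av{v'}=0,\ v\cdot n=0\text{ on }\partial M\},\\
\mathcal{Y}&=\{f\in H^3(M):\av{f}=0\}\times\{w\in H^3(M;\R^3):\dv w=0\}\times\R ,
\end{align*}
and $\mathcal{U}=\mathcal{X}\times H^4(D)\times H^3(D)$. Recall that $H^3(M)$ is an algebra and that $H^4(M)\subset C^2(M)$.

\subsection{Construction of the solution}\label{sec_ift}

We first parametrize the maps that send $\partial M$ to $\partial\Omega$. For $x=(a,s)\in M$ and $|\zeta|\le1$, put
\[
\mathrm{Exp}(x,\zeta)=\Big(\frac{a+\zeta'}{\sqrt{1+|\zeta'|^2}},\ s+\zeta_3\Big)=x+\zeta+O(|\zeta|^2).
\]
If $x\in\partial M$ and $\zeta\cdot n=0$, then $\mathrm{Exp}(x,\zeta)\in\partial M$. Extend $\Phi\circ X_0$ to $2D\times\T$ by a fixed linear extension operator that is bounded in every $C^m$ \cite{Se}. Define
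\[
\Psi(x,\zeta)=(\Phi\circ X_0)(\mathrm{Exp}(x,\zeta)),\qquad W(q)=\int_{\min I}^q\tau P'(\tau)\rd\tau ,
\]
and let $\Psi_0$ correspond to $\Phi=\mathrm{id}$. Then $\|\Psi-\Psi_0\|_{C^7}+\|W\|_{C^7}\le C\epsilon$.

From now on we allow $(\Psi,W)$ to be any element of $C^7(M\times\{|\zeta|\le\frac12\};\R^3)\times C^7(I)$ near $(\Psi_0,0)$. For $U=(\xi,q,\sigma)\in\mathcal{U}$ near $U_0=(0,q_0,0)$, let $X(x)=\Psi(x,\xi(x))$, let $\eta$ be given by \eqref{eta}, and set
\begin{equation}\label{F}
\cF(\Psi,W;U)=\Big(\partial_s\det\nabla X,\quad \curl\eta-\sigma e_3,\quad \int_M\eta_3\rd x-\int_M q_0^{-1}|\partial_sX_0|^2\rd x\Big).
\end{equation}
The last component fixes the strength of the field. We have $\cF(\Psi_0,0;U_0)=0$.

Both $X$ and $\partial_sX$ belong to $H^4$, and
\[
\curl\eta=\sum_{i=1}^3\nabla\big(q^{-1}\partial_sX^i\big)\times\nabla X^i+\nabla W(q)\times e_3\in H^3 .
\]
Hence $\cF$ takes values in $\mathcal{Y}$. Recall that the composition $(F,u)\mapsto F(\cdot,u)$ is of class $C^l$ from $C^{4+l}\times H^4$ to $H^4$. It follows that $\cF$ is $C^1$. It also follows that $\cF(\Psi_t,W;U)$ is $C^\infty$ in $(t,U)$ when $W$ is smooth and $\Psi_t(x,\zeta)$ is smooth in $(t,x,\zeta)$.

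\begin{lemma}\label{lem_DF}
The derivative $D_U\cF(\Psi_0,0;U_0)$ is an isomorphism from $\mathcal{U}$ to $\mathcal{Y}$. It is given by
\begin{equation}\label{DF}
(\xi,\dot q,\dot\sigma)\mapsto\Big(q_0\dv v,\quad \curl(Gv)-\dot\sigma e_3,\quad \int_M(Gv)_3\rd x\Big),
\end{equation}
where
\begin{equation}\label{Lambda}
v=\Lambda(\xi,\dot q):=\frac{j}{q_0}\,\partial_s\xi+\frac{j}{q_0^2}\,(\xi\cdot\nabla q_0-\dot q)\,e_3 .
\end{equation}
\end{lemma}

\begin{proof}
The variation of $X$ is $(\xi\cdot\nabla)X_0$, so the variation of $\det\nabla X$ is $\dv(j\xi)$. Since $j$, $q_0$ and $\dot q$ do not depend on $s$, formula \eqref{Lambda} gives $q_0\dv v=\dv(j\partial_s\xi)$. This proves the first component of \eqref{DF}.

Let $g=jG$ be the pull-back of the Euclidean metric by $X_0$, and let $b_0=q_0^{-1}e_3$. The one-form $\eta_0=g(b_0,\cdot)$ is closed because $\curl B_0=0$. With $\mathcal{L}$ denoting the Lie derivative, the variation of $\eta$ is
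\[
(\mathcal{L}_\xi g)(b_0,\cdot)-\dot q\,q_0^{-2}g(e_3,\cdot)
=\mathcal{L}_\xi\eta_0+g\big([b_0,\xi]-\dot q\,q_0^{-2}e_3,\ \cdot\big).
\]
Here $\mathcal{L}_\xi\eta_0=\rd(\eta_0\cdot\xi)$ and $[b_0,\xi]=q_0^{-1}\partial_s\xi+q_0^{-2}(\xi\cdot\nabla q_0)e_3$. So the variation equals $\nabla(\eta_0\cdot\xi)+Gv$. The gradient contributes neither to the curl nor to $\int_M\eta_3\rd x$, and \eqref{DF} follows.

Next, $\Lambda$ is an isomorphism from $\mathcal{X}\times H^4(D)$ to $\mathcal{V}$. Indeed, the first two components of \eqref{Lambda} determine $\xi'$, because $\av{v'}=0$ and $\av{\xi'}=0$. The average of the third component gives $\dot q=-q_0^2\av{v_3}/j$, and its remaining part determines $\xi_3$. The lemma now follows from Theorem \ref{thm_lin}, which is proved independently in Section \ref{sec_lin}.
\end{proof}

By the implicit function theorem, for $(\Psi,W)$ near $(\Psi_0,0)$ the equation $\cF=0$ has a unique solution $U$ near $U_0$. This solution is a $C^1$ function of $(\Psi,W)$, and $D_U\cF$ is invertible at it. In particular
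\begin{equation}\label{Uclose}
\|U-U_0\|_{\mathcal{U}}\le C\big(\|\Psi-\Psi_0\|_{C^7}+\|W\|_{C^7}\big).
\end{equation}

\subsection{Smoothness of the solution}

We call a vector field on $M$ \emph{admissible} if it has the form $V=(V'(a),c)$, where $c$ is a constant and $V'$ is smooth and tangent to $\partial D$. Its flow $\phi_t$ preserves $M$ and commutes with translations in $s$. The matrix $\nabla\phi_t$ is independent of $s$ and fixes $e_3$. The first step below is a version of the invariance argument of Ebin and Marsden \cite{EM}.

\begin{lemma}\label{lem_smooth}
If $\epsilon_0$ is small enough and $\Phi,P$ are smooth, then $\xi$, $q$ and $\sigma$ are smooth.
\end{lemma}

\begin{proof}
{\bf STEP 1}: Interior and tangential derivatives. Let $V$ be admissible. For small $t$ define
\begin{gather*}
\Psi_t(x,\zeta)=\Psi\big(\phi_t(x),\nabla\phi_t(x)\zeta\big),\\
U_t=\big((\nabla\phi_t)^{-1}\xi\circ\phi_t,\ \ q\circ\phi_t,\ \ (\det\nabla\phi_t)\,\sigma\circ\phi_t\big).
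\end{gather*}
Then $t\mapsto U_t$ is a continuous curve in $\mathcal{U}$. The pair $(\Psi_t,U_t)$ produces the map $X\circ\phi_t$ and the one-form $\phi_t^*\eta$, so it satisfies \eqref{eqlag}. The equation $\curl\eta=\sigma e_3$ implies that $\av{\eta_3}$ is constant on $D$, so the last component of \eqref{F} is unchanged as well. Thus $\cF(\Psi_t,W;U_t)=0$.

By local uniqueness, $U_t$ is the implicit function defined by this equation. The equation is $C^\infty$ in $(t,U)$, so $t\mapsto U_t$ is $C^\infty$ with values in $\mathcal{U}$. Differentiating at $t=0$, we obtain
\[
(V\cdot\nabla)^l\xi,\ (V\cdot\nabla)^lq\in H^4\qquad\text{for all }l .
\]
On a compact subset of the interior of $M$, $V$ can be any constant vector. By polarization, $\xi$ and $q$ are smooth in the interior. Taking $V=c_1\partial_\theta+c_2\partial_s$ shows in the same way that all the derivatives $\partial_\theta^l\partial_s^m$ of $\xi$ and $q$ are in $C^2$.

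{\bf STEP 2}: An equation for the normal derivatives. We work in the collar $\frac12\le r\le1$ and denote derivatives of $X$ and $q$ by subscripts. Let
\[
Z=X_r=(\partial_r\Psi)(x,\xi)+(\nabla_\zeta\Psi)(x,\xi)\,\partial_r\xi .
\]
Up to non-zero factors, the equations $\cF_1=0$, $\cF_2\cdot e_\theta=0$ and $\cF_2\cdot e_3=0$ read
\begin{align*}
&\partial_s\big(Z\cdot(X_\theta\times X_s)\big)=0,\\
&X_s\cdot Z_s-X_{ss}\cdot Z=\big(q^{-1}|X_s|^2-qW'(q)\big)q_r,\\
&X_\theta\cdot Z_s-\big(X_{s\theta}-q^{-1}q_\theta X_s\big)\cdot Z=q^{-1}(X_s\cdot X_\theta)\,q_r+rq\sigma .
\end{align*}
No $\theta$-derivative of $Z$ appears. Hence, for each fixed $(r,\theta)$,
\begin{equation}\label{NR}
(\cF_1,\,-\cF_2\cdot e_\theta,\,\cF_2\cdot e_3)=\cN(\partial_r\xi,q_r,\sigma)-\mathcal{R}=0,
\end{equation}
where $\cN$ is a linear ordinary differential operator of first order in $s$. Its coefficients, and $\mathcal{R}$, are smooth functions of $x$, $\xi$, $\partial_\theta\xi$, $\partial_s\xi$, $\partial_s\partial_\theta\xi$, $\partial_s^2\xi$, $q$ and $q_\theta$. Let $C^m_0$ be the space of functions in $C^m(\T)$ with zero mean. We have $\av{\partial_r\xi}=0$, and we regard $\cN$ as an operator
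\begin{equation}\label{Nspaces}
\cN:\ (C^{m+1}_0)^3\times\R\times\R\ \to\ C^m_0\times C^m(\T)\times C^m(\T).
\end{equation}

We claim that $\cN$ is invertible for every $m\ge0$. At $(\Psi_0,0;U_0)$ it is the part of the linearization that acts on $\partial_r\xi$, $\partial_r\dot q$ and $\dot\sigma$. By \eqref{DF}, this part is
\[
\cN_0(\zeta,\dot q,\dot\sigma)=\big(q_0\,y\cdot e_r,\ \ Gy\cdot e_3,\ \ Gy\cdot e_\theta-\dot\sigma\big),\qquad y=\Lambda(\zeta,\dot q).
\]
For fixed $a$, $\Lambda$ maps $(C^1_0)^3\times\R$ isomorphically onto the continuous $y$ with $\av{y'}=0$. Lemma \ref{lem_normal} below then shows that $\cN_0$ is invertible for $m=0$, uniformly on the collar. By \eqref{Uclose}, the coefficients of $\cN$ are uniformly close to those of $\cN_0$. So $\cN$ is invertible for $m=0$ if $\epsilon_0$ is small. The coefficients of $\cN$ are smooth in $s$ by STEP 1, and its leading matrix is invertible. A $C^1$ solution with $C^m$ data is therefore $C^{m+1}$. This proves the claim for every $m$, with the same $\epsilon_0$.

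{\bf STEP 3}: Induction. Suppose that all derivatives of $\xi$ and $q$ involving at most $i$ differentiations in $r$ are continuous on the collar. This holds for $i=2$ by STEP 1. Then, for every $m$, the maps $(r,\theta)\mapsto\cN$ and $(r,\theta)\mapsto\mathcal{R}$ have the same property in the spaces \eqref{Nspaces}. Inversion of operators is smooth, so $(\partial_r\xi,q_r,\sigma)=\cN^{-1}\mathcal{R}$ has this property too. The hypothesis therefore holds for $i+1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The map $Y(x)=\mathrm{Exp}(x,\xi(x))$ is $C^1$-close to the identity, so it is an embedding. It sends $\partial M$ into $\partial M$, hence onto $\partial M$, and so it is a diffeomorphism of $M$. Thus $X=\Phi\circ X_0\circ Y$ is a diffeomorphism from $M$ to $\overline\Omega$. By Lemma \ref{lem_smooth}, $(X,q)$ defines a closed-line field. By Lemma \ref{lem_lag} it solves \eqref{eq} with $p=P(q)$. Finally, \eqref{close} follows from \eqref{Uclose}.
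\end{proof}

\subsection{Nested pressure surfaces}

The following lemma is proved in Section \ref{sec_ripple}.

\begin{lemma}\label{lem_ref}
There is a solid torus $\Omega_0$ carrying a closed-line vacuum field $B_0$ which is real analytic in a neighborhood of $\overline\Omega_0$ and has period
\[
q_0(a)=q_*+\kappa|a|^2,\qquad q_*,\kappa>0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\Omega_0$ from Lemma \ref{lem_ref}. Choose $r_0<r_1<r_2<1$ such that $X_0(\{r\le r_0\})$ has volume larger than $\lambda|\Omega_0|$, and let $q_1=q_*+\kappa r_1^2$. Let $\chi$ be a smooth function with $\chi'<0$ on $(-\infty,q_1)$ and $\chi=0$ on $[q_1,\infty)$. Apply Theorem \ref{thm1} with $P=t\chi$, where $t>0$ and $\epsilon_1$ are small.

Let $\vartheta(r)$ be a smooth cutoff which vanishes for $r\le r_2$ and equals $1$ near $r=1$. Put
\[
\psi=q+\vartheta\,(q_0-q).
\]
This function depends only on $a$, so it is a first integral of $B$. It is constant on $\partial D$, and by \eqref{close} it is $C^2$-close to $q_0$. Hence it is strictly convex, it has one critical point, and its other level sets are nested closed curves.

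Where $\psi\ne q$, both functions exceed $q_1$. Therefore $p=t\chi(q)=t\chi(\psi)$ everywhere. The set $\{p>0\}=\{\psi<q_1\}$ contains $\{r\le r_0\}$ and is contained in $\{r<r_2\}$. Together with \eqref{close}, this gives all the assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $\Omega_0$ from Lemma \ref{lem_ref}, and write $\Gamma=\partial\Omega_0$. Let $\mathcal{G}$ be the compact group of isometries that preserve $\Omega_0$.

{\bf STEP 1}: No non-zero Killing field is tangent to $\Gamma$, and so $\mathcal{G}$ is finite. The vacuum fields tangent to the boundary of a solid torus form a one-dimensional space \cite{Sc}. Hence every element of $\mathcal{G}$ maps $B_0$ to $\pm B_0$. A tangent Killing field would generate rotations about a straight line, and these would preserve $B_0$. The straight line cannot meet $\overline\Omega_0$, since the field line through a common point would stay on it and could not close. So $B_0$ would be a multiple of $\nabla\varphi$ and $q_0$ a multiple of $R^2$. This is impossible, because $q_0$ has a critical point.

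{\bf STEP 2}: The family. Pick $x_*\in\Gamma$ that is fixed by no element of $\mathcal{G}\setminus\{\mathrm{id}\}$, and let $\ell$ be the field line through it. Choose $f\in C^\infty(\Gamma)$ with $f(x_*)=1$. Take its support so small that, for each $T\in\mathcal{G}\setminus\{\mathrm{id}\}$,
\begin{equation}\label{fchoice}
f(Tx_*)=0\quad\text{and}\quad f\circ T-f\text{ vanishes on an arc of }\ell .
\end{equation}
Extend $f\nu$ to a smooth vector field on $\overline\Omega_0$. For small $\epsilon\ge0$, let $(X_\epsilon,q_\epsilon)$ be the solution of Section \ref{sec_ift} for $\Phi=\mathrm{id}+\epsilon f\nu$ and $P(q)=-\epsilon^2q$. The triple $(X_\epsilon,\partial_sX_\epsilon,q_\epsilon)$ is a $C^1$ function of $\epsilon$ with values in $C^2$. Define
\[
c_\epsilon=\min_{\partial D}q_\epsilon-\epsilon^2,\qquad \Omega'_\epsilon=X_\epsilon(\{q_\epsilon<c_\epsilon\}).
\]
Since $q_\epsilon$ is strictly convex, the first item of the theorem holds for $\epsilon>0$.

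Divide the oscillation of $p_\epsilon$ on $\Omega'_\epsilon$ by the maximum of $|B_\epsilon|^2$ on the axis. This ratio is invariant under isometries and rescalings. It equals $\epsilon^2$ times a Lipschitz function of $\epsilon$ that is positive at $\epsilon=0$. It is therefore strictly increasing for small $\epsilon$, and the solutions are pairwise inequivalent.

The curve $\{q_\epsilon=c_\epsilon\}$ has the form $r=1-\epsilon m(\theta)+o(\epsilon)$, uniformly in $\theta$, with $m$ continuous. Let $d$ be the signed distance to $\Gamma$, positive outside, and let $\pi$ be the nearest-point projection onto $\Gamma$. Uniformly for $x\in\partial\Omega'_\epsilon$, we have
\begin{equation}\label{graph}
d(x)=\epsilon\,u(\pi x)+o(\epsilon),\qquad u:=f-m(\theta)\,\partial_rX_0\cdot\nu .
\end{equation}

{\bf STEP 3}: Absence of symmetry. Suppose that, along a sequence $\epsilon\to0$, there are isometries $T_\epsilon\ne\mathrm{id}$ preserving $\Omega'_\epsilon$. Each of them fixes the centroid of $\Omega_\epsilon'$. After replacing $T_\epsilon$ by a power, we may assume that it either reverses orientation or is a rotation by an angle in $[\frac\pi2,\pi]$. A subsequence then converges to some $T\in\mathcal{G}\setminus\{\mathrm{id}\}$.

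Write $T_\epsilon=\exp(K_\epsilon)T$, where the $K_\epsilon$ are Killing fields tending to $0$. Apply \eqref{graph} at $x$ and at $T_\epsilon x$, and use $d\circ T=d$. This gives
\[
(K_\epsilon\cdot\nu)\circ T=\epsilon\,(u\circ T-u)+o(\epsilon)+o(|K_\epsilon|)\qquad\text{uniformly on }\Gamma .
\]
By STEP 1, $\max_\Gamma|K\cdot\nu|$ is a norm on Killing fields. Hence $|K_\epsilon|=O(\epsilon)$. Passing to a further subsequence, we find a Killing field $K$ such that
\begin{equation}\label{limit}
u\circ T-u=(K\cdot\nu)\circ T .
\end{equation}
Now $\partial_sX_0=q_0B_0(X_0)$ and $B_0$ is analytic. So $X_0$, $\nabla X_0$ and $\nu$ are analytic in $s$ along each field line in $\Gamma$, while $m$ is constant along it. Since $T$ maps $B_0$ to $\pm B_0$, \eqref{limit} shows that $f\circ T-f$ is analytic along $\ell$. By \eqref{fchoice}, it vanishes on an arc of $\ell$ and equals $-1$ at $x_*$. This is a contradiction.
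\end{proof}

\section{Analysis of a div--curl system with an averaged constraint}\label{sec_lin}

Nothing in this section depends on the preceding proofs. We let $G$ be any smooth field of symmetric positive definite matrices on $M$. The spaces $\mathcal{V}$ and $\mathcal{Y}$, and the admissible vector fields, are as defined in Section \ref{sec_main}.

\begin{theorem}\label{thm_lin}
For every $(f,w,c)\in\mathcal{Y}$ there is a unique $(v,\sigma)\in\mathcal{V}\times H^3(D)$ such that
\begin{equation}\label{lin}
\dv v=f,\qquad \curl(Gv)-\sigma e_3=w,\qquad \int_M(Gv)_3\rd x=c .
\end{equation}
\end{theorem}

\subsection{The system for the normal derivative}

We begin with the algebraic fact that controls normal derivatives, both here and in Lemma \ref{lem_smooth}.

\begin{lemma}\label{lem_normal}
Fix $a\ne0$. Given functions $f_1,f_2,f_3$ on $\T$, the system
\begin{equation}\label{normal}
y\cdot e_r=f_1,\qquad Gy\cdot e_3=f_2,\qquad Gy\cdot e_\theta-\tau=f_3,\qquad \av{y\cdot e_\theta}=0
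\end{equation}
has a unique solution $y:\T\to\R^3$, $\tau\in\R$. It is obtained from the $f_i$ by finitely many additions, averages in $s$, and multiplications by functions that are smooth on $M\setminus\{a=0\}$. The same formula holds for distributions on $\{\frac12<r<1\}$ that satisfy \eqref{normal} with $\partial_s\tau=0$.
\end{lemma}

\begin{proof}
Let $\tilde G$ be the $2\times2$ block of $G$ corresponding to $e_\theta$ and $e_3$. It is positive definite. The first three equations therefore determine $y$ as a linear combination of $f_1,f_2,f_3,\tau$ with smooth coefficients. The coefficient of $\tau$ in $y\cdot e_\theta$ is $\tilde G^{-1}e_\theta\cdot e_\theta>0$. Its average is positive, so the last equation determines $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_lin}}

Consider the closed subspace
\[
\cE=\{E\in L^2(M;\R^3):\ \partial_sE'=\nabla_aE_3,\ \av{E_3}=0\}.
\]
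Equivalently, $E\in\cE$ if and only if $\curl E=\tau e_3$ for some distribution $\tau$ and $\int_ME_3\rd x=0$. In that case $\partial_s\tau=0$. A third description is
\begin{equation}\label{Edesc}
\cE=\{\nabla\phi+(\alpha,0):\ \phi\in H^1(M),\ \alpha\in L^2(D;\R^2)\}.
\end{equation}
To see this, take $\alpha=\av{E'}$ and let $\phi$ be the primitive of $E_3$ in $s$ with zero mean. By \eqref{Edesc}, the orthogonal complement $\cE^\perp$ consists of the fields $z$ with $\av{z'}=0$ that satisfy $\dv z=0$ and $z\cdot n=0$ in the weak sense.

\begin{lemma}\label{lem_reg}
For every $h\in H^4(M;\R^3)$ there is a unique $E\in\cE$ such that $z:=G^{-1}E-h\in\cE^\perp$. It belongs to $H^4$.
\end{lemma}

\begin{proof}
Existence and uniqueness in $L^2$ follow from the Lax--Milgram theorem. We prove the regularity in two steps.

{\bf STEP 1}: Let $V$ be admissible with flow $\phi_t$, and write $A_t=\nabla\phi_t$. By \eqref{Edesc}, the map $E\mapsto E_t:=A_t^T(E\circ\phi_t)$ is a bijection of $\cE$. A change of variables shows that $E_t$ solves the problem of the lemma with $G^{-1}$ and $h$ replaced by
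\[
(\det A_t)\,A_t^{-1}(G^{-1}\circ\phi_t)A_t^{-T}\qquad\text{and}\qquad(\det A_t)\,A_t^{-1}(h\circ\phi_t).
\]
The first of these is $C^\infty$ in $t$ with values in $L^\infty$, and the second is $C^4$ in $t$ with values in $L^2$. Therefore $t\mapsto E_t$ is $C^4$ with values in $L^2$, and $(V\cdot\nabla)^lE\in L^2$ for $l\le4$.

Take $V$ constant on a compact subset of the interior, and then $V=c_1\partial_\theta+c_2\partial_s$. By polarization, $E$ and $z$ are in $H^4_{\rm loc}$ of the interior, and $\partial_\theta^l\partial_s^mz\in L^2(M)$ for $l+m\le4$.

{\bf STEP 2}: On $\{\frac12<r<1\}$ we have
\[
\dv z=0,\qquad \curl\big(G(z+h)\big)=\tau e_3,\qquad\av{z'}=0 .
\]
Take the first equation, the $e_\theta$ and $e_3$ components of the second, and the $r$-derivative of the third. They show that $y=\partial_rz$ satisfies \eqref{normal}, where the $f_i$ are linear combinations of $z$, $\partial_\theta z$, $\partial_sz$, $h$ and $\nabla h$ with smooth coefficients.

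We differentiate the formula given by Lemma \ref{lem_normal}. A derivative of $z$ of order at most $4$ with $i+1$ differentiations in $r$ is then expressed through derivatives of $z$ of order at most $4$ with at most $i$ differentiations in $r$, and derivatives of $h$ of order at most $4$. Induction on $i$ gives $z\in H^4$, and hence $E\in H^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lin}]
If the data vanish, then $v\in\cE^\perp$ and $Gv\in\cE$. Hence $\int_Mv\cdot Gv\rd x=0$, which gives $v=0$ and $\sigma=0$.

For existence, let $u\in H^5(M)$ solve $\Delta u=f$ with $\partial_nu=0$. Since $\av f=0$, the average $\av u$ solves the homogeneous Neumann problem on $D$ and is constant. Thus $\nabla u\in\mathcal{V}$.

We also use the following consequence of the Hodge decomposition \cite{Sc}: on a compact manifold with boundary whose second de Rham cohomology vanishes, every closed two-form of class $H^3$ has a primitive of class $H^4$. This gives $F\in H^4$ with $\curl F=w$. Adding a constant multiple of $e_3$, we may assume that $\int_MF_3\rd x=c$.

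Apply Lemma \ref{lem_reg} with $h=\nabla u-G^{-1}F$, and put
\[
v=G^{-1}(E+F)=\nabla u+z .
\]
Then $v\in\mathcal{V}$ and $\dv v=f$. Since $E\in\cE\cap H^4$, we have $\curl E=\sigma e_3$ with $\sigma\in H^3(D)$, and $\int_ME_3\rd x=0$. So \eqref{lin} holds.
\end{proof}

\section{Local expansion for the period in a rippled torus}\label{sec_ripple}

It remains to construct the reference field. We use the classical bumpy torus, obtained by bending a periodic chain of magnetic mirrors. As in \cite{Lo}, its lines close because of a reflection symmetry. This is the only place where we use a symmetry of a domain.

\begin{proof}[Proof of Lemma \ref{lem_ref}]
For a large integer $N$, define coordinates $(x,y,z)$ by $R=N+x$, $Z=y$ and $\varphi=z/N$. The Euclidean metric becomes $\rd x^2+\rd y^2+(1+x/N)^2\rd z^2$, with $z\in\R/2\pi N\mathbb{Z}$. Put $\varrho=\sqrt{x^2+y^2}$, and let $I_0(\varrho)=1+\varrho^2/4+O(\varrho^4)$ be the modified Bessel function. Let $h_N(x,y)$ solve
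\[
\Delta h_N+\frac{\partial_xh_N}{N+x}-\frac{h_N}{(1+x/N)^2}=0\quad\text{for }\varrho<1,\qquad h_N=I_0(1)\quad\text{for }\varrho=1 .
\]
By the maximum principle and the Schauder estimates, $h_N$ exists and converges to $I_0(\varrho)$ in every $C^m$ as $N\to\infty$. Fix $\gamma=\frac12$. Then
\[
B_0=\nabla\big(z+\gamma\,h_N(x,y)\sin z\big)
\]
is a single-valued, real analytic vacuum field on $\{\varrho<1\}$. Its lines satisfy
\begin{equation}\label{lines}
\frac{\rd z}{\rd t}=\frac{1+\gamma h_N\cos z}{(1+x/N)^2}>0,\qquad
\frac{\rd(x,y)}{\rd z}=\frac{\gamma(1+x/N)^2\sin z}{1+\gamma h_N\cos z}\,\nabla h_N .
\end{equation}
For large $N$, the solutions starting at $z=0$ in a small fixed disc about the origin exist for $|z|\le\pi$. The right-hand side of the second equation is odd and $2\pi$-periodic in $z$. These solutions are therefore even in $z$, so they take the same value at $z=\pm\pi$ and are $2\pi$-periodic. The corresponding field lines are closed, with period
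\[
q^{(N)}=N\int_0^{2\pi}\frac{(1+x/N)^2}{1+\gamma h_N\cos z}\rd z .
\]

As a function of the initial point, $q^{(N)}/N$ converges in $C^2$ to the function $Q$ obtained by setting $N=\infty$ and $h_N=I_0$ in the integral and in \eqref{lines}. In this limit, the line starting at distance $\varrho_0$ from the origin satisfies
\[
\varrho(z)^2=\frac{1+\gamma}{1+\gamma\cos z}\,\varrho_0^2+O(\varrho_0^4).
\]
Consequently
\begin{align*}
Q&=Q(0)-\frac{\gamma(1+\gamma)}{4}\,\varrho_0^2\int_0^{2\pi}\frac{\cos z\rd z}{(1+\gamma\cos z)^3}+O(\varrho_0^4)\\
&=Q(0)+\frac{3\pi\gamma^2(1+\gamma)}{4(1-\gamma^2)^{5/2}}\,\varrho_0^2+O(\varrho_0^4).
\end{align*}
So $Q$ has a non-degenerate minimum at the origin. Fix $N$ so large that $q^{(N)}$ has a non-degenerate local minimum nearby. By the Morse lemma, a small sublevel set around this point can be parametrized by $a\in D$ in such a way that $q^{(N)}=q_*+\kappa|a|^2=:q_0(a)$.

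Let $X_0(a,s)$ be the point reached from the initial point $a$ after flowing along $B_0$ for time $q_0(a)s$. Each line crosses each section $\{z=\text{const}\}$ exactly once and transversally. Hence $X_0$ is a diffeomorphism from $M$ onto a solid torus $\overline\Omega_0$. After replacing $a_2$ by $-a_2$ if necessary, it preserves orientation. This completes the proof.
\end{proof}

\end{document}
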